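# Néel order by disorder in a fully frustrated quantum antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quantum Heisenberg antiferromagnet on the pyrochlore checkerboard has Néel long-range order in the ground state for all sufficiently large spin $S$, despite its macroscopic classical degeneracy. The staggered moment approaches saturation as $S\to\infty$. The same holds for the $J_1$–$J_2$ model at $J_2=J_1/2$. The cubic versions of the checkerboard in three or more dimensions have Néel order at positive temperature, and collinear order up to temperatures almost of order $S$. For every spin, no other wave vector can carry magnetic order in the ground state. The proof combines reflection positivity with exact commutator identities and uses no spin-wave expansion.

---

In an antiferromagnet built from corner-sharing tetrahedra, the classical energy requires only that the spins of each tetrahedron add up to zero. The number of degrees of freedom left over is proportional to the volume, and classical Heisenberg spins on the pyrochlore lattice are believed to stay disordered at all temperatures [1,2]. The central question for quantum spins is whether zero-point motion selects an ordered state from this continuum, as in "order by disorder" [3], or produces a state without magnetic order.

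The standard test case is the pyrochlore checkerboard, a square lattice with both diagonals added on every other square. Lieb and Schupp [4] proved that its ground states with periodic boundary conditions are singlets and that its uniform susceptibility is bounded. This leaves the question of order open, and approximate methods have given different answers. For $S=1/2$, exact diagonalization indicates a nonmagnetic ground state with plaquette order [5]. In linear spin-wave theory the Néel moment is destroyed for every $S$, although nonlinear corrections can restore it [6]. The harmonic zero-point energy leaves infinitely many collinear states degenerate, which led to a prediction of nematic and bond order without Néel order [7]. Néel order at large $S$ was proposed in [8], and Hizi and Henley [9] obtained it from a Hartree–Fock treatment of the quartic terms. For the $J_1$–$J_2$ square lattice at $J_2=J_1/2$, linear spin-wave theory similarly suggested a spin liquid at arbitrarily large $S$ [10].

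Rigorous proofs of Néel order rest on infrared bounds [11–13], as does the recent computer-assisted proof for the spin-1/2 square lattice [14]. The stiffness in these bounds is the classical one. On the checkerboard it vanishes on an entire band, and only the total spins of the tetrahedra are controlled. The proofs of order by disorder in [15] concern discrete symmetries broken by thermal fluctuations.

In this letter we settle the question for large spin by proving an infrared bound whose stiffness comes entirely from quantum fluctuations. To our knowledge this is the first proof of magnetic order in the ground state of a Heisenberg antiferromagnet whose classical ground states have an extensive number of degrees of freedom.

The lattice is $(\mathbb Z/L\mathbb Z)^d$, with $d\ge2$, $L\ge 6$ even, and $N=L^d$ sites. A *box* is a unit cube whose lowest corner has all coordinates even or all coordinates odd. Each site lies in two boxes, and for $d=2$ the boxes are the crossed squares. Writing $\mathbf s(F)=\sum_{x\in F}\mathbf s_x$ for spin-$S$ operators $\mathbf s_x$, we take
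$$
H=\frac12\sum_{\text{boxes }F}\mathbf s(F)^2+\frac12\sum_{\text{cells }F}J_F\,\mathbf s(F)^2 . \tag{1}
$$
The second sum runs over all edges, squares, …, unit cubes of the lattice. We assume that $0\le J_F\le1$ and that the $J_F$ are invariant under reflection in every plane $x_i\in\mathbb Z+\frac12$. The checkerboard and its cubic versions have $J_F=0$. For $d=2$, putting $J_F=1$ on the uncrossed squares and $J_F=0$ elsewhere gives the model with $J_2=J_1/2$.

Set
$$
\hbar=\frac1{\sqrt{S(S+1)}},\qquad \boldsymbol\sigma_x=\hbar\,\mathbf s_x,\qquad
\mathbf n_x=(-1)^{x_1+\dots+x_d}\boldsymbol\sigma_x,\qquad
Q^{ab}_x=\tfrac12(\sigma^a_x\sigma^b_x+\sigma^b_x\sigma^a_x).
$$
Then $\boldsymbol\sigma_x\cdot\boldsymbol\sigma_x=1$ and $[\sigma^a_x,\sigma^b_x]=i\hbar\sum_c\epsilon_{abc}\sigma^c_x$. A bar denotes the average over all sites, and $\langle\cdot\rangle$ is the Gibbs state at inverse temperature $\beta$. The limit $\beta=\infty$ is the equal-weight average over the ground states. Constants $C$ depend only on $d$ and on the small exponents $\delta,\varepsilon$. We shall prove the following for any $0<\delta\le1/8$.

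**(A)** *Let $L\ge S$. Let $\beta\ge L$ if $d=2$, and $\beta\ge S^\delta$ if $d\ge3$. Then*
$$
\langle\bar{\mathbf n}\cdot\bar{\mathbf n}\rangle\ \ge\ 1-CS^{-\delta/4}. \tag{2}
$$
*In particular, the ground state has Néel long-range order for all sufficiently large $S$.*

**(B)** *If $d\ge3$ and $\beta\ge S^{\delta-1}$, then*
$$
\sum_{a,b}\big\langle(\bar Q^{ab}-\tfrac13\delta_{ab})^2\big\rangle\ \ge\ \tfrac23-CS^{-\delta/2}. \tag{3}
$$

**(C)** *For every $S\ge\frac12$ there is a constant $C_S$ such that, at $\beta=\infty$, for every lattice wave vector $k$ and every $j$ with $e^{ik_j}\ne-1$,*
$$
\Big\langle\Big|\frac1N\sum_xe^{ik\cdot x}\mathbf s_x\Big|^2\Big\rangle\le\frac{C_S\,N^{-1/3}}{|1+e^{ik_j}|^2}. \tag{4}
$$

The idea is as follows. Reflection positivity ties the left half of a box to its right half, and in the Néel state the spin of either half nearly vanishes. Commutators of these half-box spins and their time derivatives nevertheless reproduce each individual spin exactly. We show that the tie extends to such commutators at a small cost. The use of commutators is modeled on quantum control theory [16].

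We begin with notation. Put $\mathcal H=\hbar H$ and $\tilde\beta=\beta/\hbar$. Up to a constant,
$$
\mathcal H=\hbar^{-1}\sum_{\{u,v\}}J_{uv}\,\boldsymbol\sigma_u\cdot\boldsymbol\sigma_v ,
$$
where $0\le J_{uv}\le C$, and $J_{uv}=0$ unless $u$ and $v$ lie in a common unit cube. Distances are measured in the maximum norm. Write $DA=[\mathcal H,A]$ and $A(s)=e^{s\mathcal H}Ae^{-s\mathcal H}$. The symbol $T$ orders later times to the left.

Call a polynomial in the $\sigma^a_x$ *bounded* if its degree and the sum of the moduli of its coefficients are at most $C$. The derivation $D$ preserves this class. The commutator of two bounded polynomials is $\hbar$ times a bounded polynomial. Since $D$ turns a monomial of degree $j$ into at most $Cj$ monomials of degree $j+1$ with bounded coefficients, we also have
$$
\|D^j\sigma^a_x\|\le C^j j!\,. \tag{5}
$$

For Hermitian $A$ let $c_A(s)=\langle A(s)A\rangle$. In an eigenbasis of $\mathcal H$, with $Z$ the partition function,
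$$
c_A(s)=Z^{-1}\sum_{k,l}|A_{kl}|^2e^{-(\tilde\beta-s)E_k-sE_l}.
$$
This function is nonnegative, convex and symmetric about $\tilde\beta/2$, and $c_A'(0)=-\frac12\langle[A,DA]\rangle$. For $0<\tau\le\tilde\beta/2$ define a real symmetric form on Hermitian operators by
$$
(A,B)_\tau=\tau^{-2}\int_0^\tau\!\!\int_0^\tau\langle T A(s)B(s')\rangle\,ds\,ds' .
$$
Put $|A|_\tau^2=(A,A)_\tau$ and $\|A\|_2^2=\langle A^*A\rangle$. The properties of $c_A$ give a splitting into a slow and a fast part,
$$
\|A\|_2^2=|A|_\tau^2+V_\tau(A),\qquad 0\le V_\tau(A)\le\min\big\{\|A\|_2^2,\ \tau\langle[A,DA]\rangle\big\}. \tag{6}
$$
Both $|\cdot|_\tau$ and $V_\tau^{1/2}$ are seminorms. As in [12], the fast part will be controlled by the double commutator.

Now fix a mirror plane. Together with the opposite plane, it cuts the torus into a left and a right half. Let $\theta$ be the antilinear automorphism that sends $\boldsymbol\sigma_x$ to $-\boldsymbol\sigma_{x'}$, where $x'$ is the mirror image of $x$. Thus $\theta\mathbf n_x=\mathbf n_{x'}$ and $\theta Q_x=Q_{x'}$. As observed in [4], the bonds that cross the plane within a box form a single antiferromagnetic bond between its two halves. The same is true for every cell, so
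$$
\mathcal H=\mathcal H_L+\theta\mathcal H_L-\sum_\alpha t_\alpha\,\theta t_\alpha .
$$
Here $\mathcal H_L$ and the Hermitian operators $t_\alpha$ act on the left half. There is one $t_\alpha$ for each spin component and each term of (1) that is cut. For a box, $t_\alpha$ is $\hbar^{-1/2}$ times the sum of $\sigma_u^a$ over its left face.

Expanding $e^{-\tilde\beta\mathcal H}$ in the crossing term gives a sum of squares [12,17], which we write in Fock space. For $\xi_i=(\alpha_i,s_i)$ with $0\le s_i\le\tilde\beta$, let
$$
\Psi_n(\xi_1,\dots,\xi_n)=Z^{-1/2}\,\mathrm{tr}_L\Big[e^{-\tilde\beta\mathcal H_L}\,T\prod_{i=1}^n e^{s_i\mathcal H_L}t_{\alpha_i}e^{-s_i\mathcal H_L}\Big].
$$
Since $\mathrm{tr}(A\,\theta B)=\mathrm{tr}_LA\;\overline{\mathrm{tr}_LB}$ for left operators, the Dyson series says that
$$
\|\Psi\|^2:=\sum_n\frac1{n!}\int|\Psi_n|^2=1 .
$$
For real square-integrable $f$, the annihilation operator is $(a(f)\Psi)_n=\int f(\xi)\Psi_{n+1}(\xi,\cdot)\,d\xi$. It obeys $[a(f),a(g)^*]=\int fg$. The $\Psi_n$ grow at most exponentially in $n$, so any polynomial in $a$ and $a^*$ may be applied to $\Psi$.

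The operator $a(f)$ inserts $t(f)=\sum_\alpha\int f(\alpha,s)t_\alpha(s)\,ds$ into the left trace. Let $P,P'$ be polynomials in such $t(f)$, and use the same letters for the corresponding polynomials in the $a(f)$. The Dyson series then gives
$$
\langle T\,P\,\theta P'\rangle=(P'\Psi,P\Psi). \tag{7}
$$
Inserting instead a Hermitian left operator $A$, integrated over $[0,\tau]$, gives a vector of squared norm $\tau^2(A,\theta A)_\tau$. Hence
$$
(A,\theta A)_\tau\ge0 . \tag{8}
$$

Our main estimate concerns the slow part of a difference across the plane. Let $A_x$ be a fixed component of $Q_x$ or of $\mathbf n_x$, and put
$$
K=1\ \text{ for }Q,\qquad K=1/\hbar\ \text{ for }\mathbf n .
$$
Let $\Gamma$ be a set of $R$ sites in the left layer adjacent to the plane. Put $G_x=A_x-\theta A_x$ and $G=\sum_{x\in\Gamma}G_x$. We claim that for every $S\ge\frac12$ and every $\varepsilon>0$,
$$
|G|_\tau^2\ \le\ C\,\frac{KR}{\tau}\Big(\frac{R\tau}{\hbar}\Big)^{\varepsilon},\qquad 1\le\tau\le\tilde\beta/2 . \tag{9}
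$$

The first step toward (9) is algebraic. The left faces of the boxes cut by the plane tile the adjacent layer. Let $F_x$ be the face containing $x$. The other box containing $x$ also has a face in this layer; let $y$ be the corner of that face opposite to $x$. For $d=2$, the faces $F_x$ and $F_y$ are consecutive pairs of sites in a column.

The only bond between $F_x$ and $F_y$ is $xy$, and $J:=J_{xy}\ge1$. Let $t^a$ and $t'^b$ be the operators $t_\alpha$ belonging to these two boxes. The only part of $Dt'^b$ that acts on $F_x$ is $-i\hbar^{-1/2}J(\boldsymbol\sigma_x\times\boldsymbol\sigma_y)^b$. Therefore
$$
W^{ab}:=J^{-1}[t^a,Dt'^b]=J^{-1}\hbar^{-1/2}[\sigma^a_x,Dt'^b]=\delta_{ab}\,\boldsymbol\sigma_x\cdot\boldsymbol\sigma_y-\sigma_x^b\sigma_y^a . \tag{10}
$$
It follows that
$$
\sigma_x^b\sigma_y^a=\tfrac12\delta_{ab}\sum_cW^{cc}-W^{ab},\qquad
\sigma_x^a\sigma_x^b=\sum_c(\sigma_x^a\sigma_y^c)(\sigma_x^b\sigma_y^c). \tag{11}
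$$
Thus $Q_x$ is a linear combination of products $WW$.

To reach $\boldsymbol\sigma_x$ itself, use (10), the Leibniz rule, and $\sum_cW^{cb}\sigma_x^c=i\hbar\sum_{c,g}\epsilon_{cbg}\sigma_y^c\sigma_x^g$. They give
$$
W^{ab}\sigma_y^e=J^{-1}\hbar^{-1/2}\sum_c[\sigma_x^a\sigma_x^c,Dt'^b]\,(\sigma_x^c\sigma_y^e)-i\hbar\sum_{c,g}\epsilon_{cbg}(\sigma_x^a\sigma_y^c)(\sigma_x^g\sigma_y^e). \tag{12}
$$
By (11), $\sigma_x^b=\sum_a(\sigma_x^b\sigma_y^a)\sigma_y^a$ is a linear combination of the operators (12). In both cases, then, $A_x$ is exactly a sum of at most $C$ terms of the forms
$$
WW\qquad\text{and}\qquad[Dt',WW]\,W, \tag{13}
$$
with coefficients of modulus at most $CK^{1/2}$.

Next we realize these terms as time-ordered products in a short time slab $[-\eta,\eta]$. Choose an integer $\ell$ with $(\ell-13)\varepsilon\ge140$, and put
$$
\eta=\eta_0\Big(\frac{\hbar}{2R\tau}\Big)^{\varepsilon/20},\qquad \rho=\eta^{\ell-13}\hbar^{-7}\le\frac1{R\tau}. \tag{14}
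$$
Here $\eta_0\le\frac14$ is a constant so small that, by (5), the Taylor series of $\sigma_x^a(s)$ converges geometrically on the slab.

Divide the slab into 14 equal intervals. For each interval $I$ and for $k=0,1$, rescaling a fixed polynomial gives a real function $\varphi_{I,k}$ supported in $I$ such that
$$
\int\varphi_{I,k}(s)\frac{s^j}{j!}\,ds=\delta_{jk}\quad(0\le j\le\ell),\qquad
\int|\varphi_{I,k}|\le C\eta^{-1},\qquad\int\varphi_{I,k}^2\le C\eta^{-3}.
$$
A *probe* of $D^kt_\alpha$ is the expression $\int f(s)t_\alpha(s)\,ds$ with $f=\varphi_{I,k}-\varphi_{I',k}$, where $I$ is later than $I'$. All moments of $f$ up to order $\ell$ vanish.

Consider a time-ordered product of at most 14 probes or mirror images of probes. To *truncate* it means to replace each $t_\alpha(s)$ and $\theta t_\alpha(s)$ by its Taylor polynomial of degree $\ell$. Each such factor has norm at most $C\hbar^{-1/2}$ and changes by at most $C\hbar^{-1/2}\eta^{\ell+1}$. Truncation therefore changes the product by at most $C\rho$ in norm.

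After truncation, a probe inserts exactly $D^kt_\alpha$ in the interval $I$ and subtracts the same insertion in $I'$. So a probe whose two intervals enclose a group of other probes produces the commutator with that group. Groups in consecutive intervals multiply. Finally, take four intervals $I_1,I_2,I_3,I_4$, latest first, with a probe of $t$ on $I_1,I_3$ and a probe of $Dt'$ on $I_2,I_4$. Their time-ordered product is
$$
t\,Dt'-t\,Dt'-Dt'\,t+t\,Dt'=[t,Dt'] .
$$
By (13), there is thus a polynomial $P_x$ whose truncated time-ordered product equals $A_x$. It has at most $C$ monomials, with coefficients at most $CK^{1/2}$. Each monomial is a product of at most seven probes with disjoint supports.

Although each $t_\alpha$ has norm of order $\hbar^{-1/2}$, products of probes carry no negative power of $\hbar$. Precisely, for any $n\le14$ probes or mirror images of probes, with supports that may overlap,
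$$
\big\|T(\text{product of the } n \text{ probes})\big\|\le C\eta^{-n}. \tag{15}
$$
Since $\rho\le1$, it suffices to prove this after truncation. Let $U_i(s)$ be $\hbar^{1/2}$ times the Taylor polynomial in the $i$th probe. It is a bounded polynomial in the spins, and $\int f_iU_i=0$.

The product $T\,U_1(s_1)\cdots U_n(s_n)$ is the coefficient of $z_1\cdots z_n$ in $T\prod_ie^{z_iU_i(s_i)}=e^{\Omega}$, where $\Omega$ is the formal Baker–Campbell–Hausdorff series. It therefore equals
$$
\sum_k\frac1{k!}\sum\Omega_{B_1}\cdots\Omega_{B_k}.
$$
The inner sum is over ordered partitions of $\{1,\dots,n\}$ into $k$ blocks, and $\Omega_B$ is the coefficient of $\prod_{i\in B}z_i$ in $\Omega$. Setting the other $z_i$ to zero shows that $\Omega_B$ depends only on the times $s_i$ with $i\in B$. Hence the integral against $\prod_if_i(s_i)$ factorizes over blocks.

A block with one element integrates to zero. If $|B|\ge2$, then $\Omega_B$ is a combination of $(|B|-1)$-fold commutators, so $\|\Omega_B\|\le C\hbar^{|B|-1}\le C\hbar^{|B|/2}$. These factors cancel the prefactor $\hbar^{-n/2}$, which proves (15).

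Now shift the slab into $[0,\tilde\beta]$, and regard a monomial of $P_x$ as the Fock space operator $\prod_{i=1}^na(f_i)$, with $n\le7$. The $f_i$ are orthogonal. The commutation relations, (7) and (15) give
$$
\Big\|\prod_ia(f_i)^*\Psi\Big\|^2=\sum_{B\subset\{1,\dots,n\}}\Big(\prod_{i\notin B}\int f_i^2\Big)\Big\|\prod_{i\in B}a(f_i)\Psi\Big\|^2\le C\eta^{-21}.
$$
The term $B=\{1,\dots,n\}$ is the squared norm of the monomial itself applied to $\Psi$. Consequently
$$
\|(P_x-P_x^*)\Psi\|^2\le CK\eta^{-21}. \tag{16}
$$

We can now prove (9). The set $\Gamma$ splits into at most $C$ subsets in each of which distinct sites are more than $2\ell+4$ apart. By the triangle inequality we may assume that $\Gamma$ has this property. Then different $P_x$ involve different indices $\alpha$. Moreover, the Taylor polynomials belonging to different $x$, including their mirror images, act on disjoint sets of sites.

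Let $M=\lfloor\tau/2\eta\rfloor$ and $s_j=(j-\frac12)\tau/M$ for $j=1,\dots,M$. For $\mu=(j,x)$, let $P_\mu$ be $P_x$ shifted in time by $s_j$. If $\mu\ne\nu$, then $P_\mu$ commutes with $P_\nu^*$, so (7) gives
$$
\big((P_\mu-P_\mu^*)\Psi,\,(P_\nu-P_\nu^*)\Psi\big)=-\big\langle T(P_\mu-\theta P_\mu)(P_\nu-\theta P_\nu)\big\rangle .
$$
Since $\|\sum_\mu(P_\mu-P_\mu^*)\Psi\|^2\ge0$, we obtain from (16)
$$
\sum_{\mu\ne\nu}\big\langle T(P_\mu-\theta P_\mu)(P_\nu-\theta P_\nu)\big\rangle\le CKMR\,\eta^{-21}. \tag{17}
$$

The term with $\mu=(j,x)$ and $\nu=(k,z)$ equals $\langle T\,G_x(s_j)G_z(s_k)\rangle+O(K\rho)$. For $j\ne k$, the slabs are disjoint and we truncate in each one separately. The error is controlled by Hölder's inequality, $|\langle X(s)Y\rangle|\le\|X\|\,\|Y\|$ for $0\le s\le\tilde\beta$. For $j=k$ and $x\neq z$, we truncate the whole product, which then factorizes because the two sets of sites are disjoint. Adding the terms $\mu=\nu$, for which $\langle G_x^2\rangle\le4$, we find
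$$
\sum_{j,k}c_G(|s_j-s_k|)\le CK\big(MR\,\eta^{-21}+M^2R^2\rho\big).
$$

Divide $[0,\tau]^2$ into $M^2$ equal squares. The function $c_G$ decreases on $[0,\tau]$, so on the square $(j,k)$ it is at most $c_G\big((|j-k|-1)_+\,\tau/M\big)$. Hence $|G|_\tau^2$ is at most $3M^{-2}$ times the sum above. With $M\ge\tau/4\eta$ and (14), this gives $|G|^2_\tau\le CKR\,\eta^{-20}/\tau$, which is (9).

Statement (C) follows at once. Put $p=k-(\pi,\dots,\pi)$, and let $e_j$ be the $j$th unit vector. Then
$$
\sum_xe^{ip\cdot x}\mathbf n_x=(e^{ip_j}-1)^{-1}\sum_xe^{ip\cdot(x+e_j)}(\mathbf n_x-\mathbf n_{x+e_j}).
$$
Let $Y$ be the real or imaginary part of a component of $N^{-1}\sum_xe^{ip\cdot x}\mathbf n_x$. By (9) with $R=1$, we have $|Y|_\tau^2\le C_S|e^{ip_j}-1|^{-2}\tau^{\varepsilon-1}$. By (6), $V_\tau(Y)\le C_S\tau/N$. Taking $\varepsilon=1/3$ and $\tau=N^{1/2}$ proves (4).

From now on we may assume that $S$ is large, since (2) and (3) are otherwise trivial for large $C$. To pass from neighboring layers to distant ones we use a familiar convexity that follows from reflection positivity [17]. Fix a coordinate direction and a cross-section $\Gamma$ of $R$ sites. Let $A_j$ be the average of $A_x$ over the copy of $\Gamma$ in layer $j$, and put
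$$
g_j(r)=|A_j-A_{j+r}|_\tau^2,\qquad g=\max_jg_j(1).
$$
The lattice reflections preserve $H$ and change $A$ at most by an overall sign. So $|A_j|_\tau$ is independent of $j$, and $g_{j-2}=g_j$.

For odd $r\le L-5$, apply (8) to $A_j-A_{j-2}$ and the plane at $j+r/2$. The result is
$$
g_j(r)-2g_j(r+2)+g_j(r+4)\le0 .
$$
Thus $g_j$ is concave on the odd integers between $1$ and $L-1$. Since $g_j(3)\le9g$, we get $g_j(r)\le5rg$ for odd $r$. The triangle inequality then gives $g_j(r)\le10rg$ for all $1\le r<L$. By (9),
$$
|A_j-A_{j+r}|_\tau^2\le C\,\frac{Kr}{R\tau}\Big(\frac{R\tau}\hbar\Big)^\varepsilon . \tag{18}
$$

Let $A_{[r]}$ be the average of $A_x$ over the cube $\{0,\dots,r-1\}^d$. Put $Y=A_{[r]}-A_{[r']}$, where $r\le r'\le\min(2r,L)$. Changing one side length at a time expresses $Y$ as a sum of $d$ averages of differences of the type (18), with $r^{d-1}\le R\le(2r)^{d-1}$.

Also, $Y=\sum_xw_xA_x$ with $\sum_xw_x^2\le Cr^{-d}$. The commutator $[A_x,DA_z]$ is $O(\hbar)$ and vanishes when $x$ and $z$ are more than distance one apart. So $\langle[Y,DY]\rangle\le C\hbar r^{-d}$, and (6) gives
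$$
\|Y\|_2^2\le C\Big[\frac{Kr^{2-d}}{\tau}\Big(\frac{r^d\tau}\hbar\Big)^\varepsilon+\hbar\tau r^{-d}\Big].
$$
Choose $\tau=\min\{r(K/\hbar)^{1/2},\tilde\beta/2\}$. This lies between $1$ and $r/\hbar$ under the hypotheses of either (A) or (B). After renaming $\varepsilon$, which we take smaller than $1/2$, we have
$$
\|Y\|_2^2\le C\Big(\frac r\hbar\Big)^\varepsilon\Big[(K\hbar)^{1/2}r^{1-d}+\frac{K\hbar}\beta\,r^{2-d}\Big].
$$
For $d\ge3$ both terms in the bracket decay at least as fast as $1/r$. For $d=2$ the first term dominates, because $\beta\ge L\ge r$ and $K\hbar\le1$. Summing the norms over the scales $r,2r,4r,\dots,L$ gives
$$
\|A_{[r]}-\bar A\|_2^2\le C\Big[(K\hbar)^{1/2}+\frac{K\hbar}\beta\Big]\hbar^{-\varepsilon}r^{\varepsilon-1}. \tag{19}
$$

For $Q$ we have $K=1$, so (19) is already small at $r=1$:
$$
\|Q_x^{ab}-\bar Q^{ab}\|_2^2\le C\hbar^{-\varepsilon}\big(\hbar^{1/2}+\hbar/\beta\big). \tag{20}
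$$
The reflections act transitively on sites, so this holds for every $x$, and the left side equals $\langle(Q_x^{ab})^2\rangle-\langle(\bar Q^{ab})^2\rangle$. Since $\sum_aQ_x^{aa}=1$ and $\sum_{a,b}(Q_x^{ab})^2=1+O(\hbar)$, taking $\varepsilon=\delta/2$ proves (B).

For $\mathbf n$ we have $K\hbar=1$, and (19) is small only at large $r$. It remains to prove Néel order at short distances. Here the collinear order helps: a spin locked to a global axis has little weight at high frequencies.

Assume the hypotheses of (A), and put $\Delta=\hbar^{1/4-\varepsilon/2}$. Fix $x$ and define the Hermitian operators
$$
\tilde Q=\frac1N\sum_{z\ne x}Q_z,\qquad X^a=\sum_b\tilde Q^{ab}\sigma_x^b .
$$
By (20) and $L\ge S$, we have $\|Q_x^{ab}-\tilde Q^{ab}\|_2\le C\Delta$. In any bounded polynomial we can therefore replace a factor $\tilde Q$ by $Q_x$ with an error at most $C\Delta$ in $\|\cdot\|_2$. To see this, commute the difference to the right end, which costs $O(\hbar)$. Since $\sum_bQ_x^{ab}\sigma_x^b=\sigma_x^a+O(\hbar)$, it follows that
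$$
\|\sigma_x^a-X^a\|_2\le C\Delta . \tag{21}
$$

The entries of $\tilde Q$ and $D\tilde Q$ are spatial averages of local bounded polynomials. Their commutators with one another, with $\sigma_x^a$ and with $D\sigma_x^a$ are $O(\hbar/N)$. Hence
$$
\sum_a[X^a,DX^a]=\sum_{a,b,c}\Big(\tilde Q^{ac}[\sigma_x^c,\sigma_x^b]\,D\tilde Q^{ab}+\tilde Q^{ac}\tilde Q^{ab}[\sigma_x^c,D\sigma_x^b]\Big)+O(\hbar/N). \tag{22}
$$

For the first term, let $Y=iD\tilde Q^{ab}$. Then $c_Y=c''_{\tilde Q^{ab}}$, so
$$
\int_0^{\tilde\beta}c_Y(s)\,ds=\langle[\tilde Q^{ab},D\tilde Q^{ab}]\rangle\le C\hbar/N .
$$
Also $\langle[Y,DY]\rangle\le C\hbar/N$. By (6) with $\tau=1$, $\|Y\|_2^2\le C\hbar/N$. So the expectation of the first term in (22) is at most $C\hbar\Delta$.

For the second term, use
$$
[\sigma_x^c,D\sigma_x^b]=\hbar\sum_vJ_{xv}\big(\sigma_x^b\sigma_v^c-\delta_{bc}\,\boldsymbol\sigma_x\cdot\boldsymbol\sigma_v\big).
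$$
Replace both factors $\tilde Q$ by $Q_x$, and use $\sum_aQ_x^{ac}Q_x^{ab}=\sigma_x^c\sigma_x^b+O(\hbar)$. The total error in the expectation is $O(\hbar\Delta)$. What remains vanishes, because
$$
\sum_{b,c}\sigma_x^c\sigma_x^b\big(\sigma_x^b\sigma_v^c-\delta_{bc}\,\boldsymbol\sigma_x\cdot\boldsymbol\sigma_v\big)=0 .
$$
Each $\langle[X^a,DX^a]\rangle$ is nonnegative, so each is at most $C\hbar\Delta$. Together with (6) and (21), this yields
$$
V_\tau(n_x^a)\le 2V_\tau(\sigma_x^a-X^a)+2V_\tau(X^a)\le C(\Delta^2+\hbar\tau\Delta). \tag{23}
$$

Now let $x$ and $z$ be nearest neighbors. Take $\tau=\frac14\hbar^{-1-\delta}$, which is at most $\tilde\beta/2$ because $\beta\ge S^\delta$. Bound the slow part by (9) with $R=1$, and the fast part by (23). Since $\delta\le1/8$,
$$
\|n_x^a-n_z^a\|_2^2\le C\Big[\frac{(\tau/\hbar)^\varepsilon}{\hbar\tau}+\Delta^2+\hbar\tau\Delta\Big]\le C\hbar^{\delta-3\varepsilon}. \tag{24}
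$$
We use (24) and the triangle inequality up to the scale $r=\lceil\hbar^{-\delta/3}\rceil\le L$, and (19) beyond it. By site transitivity,
$$
1-\langle\bar{\mathbf n}\cdot\bar{\mathbf n}\rangle=\sum_a\|n_0^a-\bar n^a\|_2^2
\le C\big(r^2\hbar^{\delta-3\varepsilon}+\hbar^{-\varepsilon}r^{\varepsilon-1}\big)\le C\hbar^{\delta/3-3\varepsilon}.
$$
The choice $\varepsilon=\delta/36$ proves (A).

By the theorem of Koma and Tasaki [18], the long-range order in (2) implies a spontaneous staggered magnetization in the infinite system. It also closes the spin gap of the checkerboard, by the argument of [19]. All ground states are singlets [4], so $\bar n^a$ maps them to triplets. Since $\langle[\bar n^a,[H,\bar n^a]]\rangle\le C/N$, the bound (2) shows that for large $S$ the lowest triplet lies within $C/N$ of the ground state energy.

The two values of $K$ match the two energy scales of spin-wave theory. Collinearity is selected at order $S$ [7], and the Néel pattern only at order $(\ln S)^2$ [9]. Correspondingly, for $d\ge3$ we obtain collinear order up to temperature $S^{1-\delta}$ and Néel order up to temperature $S^{-\delta}$.

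We have not optimized the exponents or computed the smallest spin for which the proof gives order. Some restriction on $S$ is expected, since the spin-1/2 checkerboard appears to be nonmagnetic [5]; for small spin, (C) shows that Néel order is the only magnetic possibility. The three-dimensional pyrochlore lattice lacks the reflection positivity used here, and the nature of its ground state remains open.

### References

[1] P. W. Anderson, Phys. Rev. **102**, 1008 (1956); J. Villain, Z. Phys. B **33**, 31 (1979).

[2] R. Moessner and J. T. Chalker, Phys. Rev. Lett. **80**, 2929 (1998); Phys. Rev. B **58**, 12049 (1998).

[3] E. F. Shender, Sov. Phys. JETP **56**, 178 (1982); C. L. Henley, Phys. Rev. Lett. **62**, 2056 (1989).

[4] E. H. Lieb and P. Schupp, Phys. Rev. Lett. **83**, 5362 (1999), math-ph/9908019.

[5] S. E. Palmer and J. T. Chalker, Phys. Rev. B **64**, 094412 (2001); J.-B. Fouet, M. Mambrini, P. Sindzingre and C. Lhuillier, Phys. Rev. B **67**, 054411 (2003).

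[6] B. Canals, Phys. Rev. B **65**, 184408 (2002), cond-mat/0102233.

[7] O. Tchernyshyov, O. A. Starykh, R. Moessner and A. G. Abanov, Phys. Rev. B **68**, 144422 (2003), cond-mat/0301303.

[8] R. Moessner, O. Tchernyshyov and S. L. Sondhi, J. Stat. Phys. **116**, 755 (2004), cond-mat/0106286.

[9] U. Hizi and C. L. Henley, Phys. Rev. B **80**, 014407 (2009), arXiv:0811.0395.

[10] P. Chandra and B. Douçot, Phys. Rev. B **38**, 9335 (1988).

[11] J. Fröhlich, B. Simon and T. Spencer, Commun. Math. Phys. **50**, 79 (1976).

[12] F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978).

[13] E. J. Neves and J. F. Perez, Phys. Lett. A **114**, 331 (1986); T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988).

[14] N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer and E. Khalaf, arXiv:2611.03241 (2026).

[15] M. Biskup, L. Chayes and S. A. Kivelson, Ann. Henri Poincaré **5**, 1181 (2004); M. Biskup, L. Chayes and S. Starr, Commun. Math. Phys. **269**, 611 (2007).

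[16] See, for example, D. Burgarth, S. Bose, C. Bruder and V. Giovannetti, Phys. Rev. A **79**, 060305(R) (2009).

[17] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. **62**, 1 (1978).

[18] T. Koma and H. Tasaki, Commun. Math. Phys. **158**, 191 (1993).

[19] P. Horsch and W. von der Linden, Z. Phys. B **72**, 181 (1988).
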